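\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rs}{\rho_{\mathrm{s}}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Superfluidity Implies Bose--Einstein Condensation\\ in the Bose--Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the Bose--Hubbard model in dimension $d\geq 3$, at
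arbitrary density and arbitrary repulsion. We prove that the condensate density
is bounded below by a fixed power of the superfluid density, uniformly in the
volume. In the thermodynamic limit, a superfluid ground state is therefore Bose
condensed. The same conclusion holds if the structure factor grows at least
linearly at small momenta. The proof uses no small parameter, no uniform
spectral gap and no reflection positivity.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Lambda=(\bZ/L\bZ)^d$, with $d\geq3$ and $L\geq4$ even, and let $V=L^d$. We
study $N\geq1$ bosons on $\Lambda$, at density $\rho=N/V$, with the
Bose--Hubbard Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{x\in\Lambda}\sum_{i=1}^d\big(a^*_{x+e_i}a_x+a_x^*a_{x+e_i}\big)
+\frac U2\sum_{x\in\Lambda}n_x(n_x-1).
\end{equation}
Here $n_x=a_x^*a_x$ and $U>0$. This is the standard model for strongly
interacting bosons and for the transition between a superfluid and a Mott
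insulator \cite{FWGF}. By the Perron--Frobenius theorem, $H$ has a unique
normalized positive $N$-particle ground state $\psi$, which is invariant under
all symmetries of the lattice. We write $E_N$ for its energy and
$\langle\,\cdot\,\rangle$ for expectations in $\psi$.

\smallskip

The one-particle density matrix and the \emph{condensate density} are
\[
\gamma(x)=\langle a_x^*a_0\rangle\geq0,\qquad
\rho_0=\frac1V\sum_{x\in\Lambda}\gamma(x).
\]
Thus $\rho_0V$ is the expected number of particles with momentum zero.
Bose--Einstein condensation means that $\rho_0$ stays away from zero as
$L\to\infty$ at fixed $U$ and $\rho$.

Superfluidity is defined through the response to a phase twist
\cite{FBJ,LSY}. Let $E_N(\theta)$ be the ground state energy after the terms
$a^*_{x+e_1}a_x$ in \eqref{eq:H} have been multiplied by $e^{i\theta}$, and
their adjoints by $e^{-i\theta}$. The \emph{superfluid density} is
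\begin{equation}\label{eq:rs}
\rs=\frac1{2V}E_N''(0).
\end{equation}
Up to normalization, this is also Kohn's Drude weight \cite{K}. It satisfies
$0\leq\rs\leq\rho$, and $\rs=\rho$ for the ideal gas.

The relation between these two notions is an old problem, discussed as
unresolved in \cite[Section 5.2]{LSSY}. There is no implication from
superfluidity to condensation in general: the one-dimensional hard-core gas is
superfluid and has no condensate. Our main result establishes this implication
for \eqref{eq:H}, throughout the ground state phase diagram.

\begin{theorem}\label{thm:main}
Let $d\geq3$, $U>0$ and $\bar\rho>0$. There is a constant
$c=c(d,U,\bar\rho)>0$ such that
\begin{equation}\label{eq:main}
\rho_0\geq c\,\rs^{\,4d+6}
\end{equation}
for all even $L\geq4$ and all $1\leq N\leq\bar\rho L^d$. In particular, along
every thermodynamic sequence, $\liminf\rs>0$ implies $\liminf\rho_0>0$.
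\end{theorem}

A second signature of a superfluid, which goes back to Feynman \cite{Fe}, is
the linear behaviour at small $k\in\Lambda^*=(2\pi\bZ/L)^d\cap(-\pi,\pi]^d$ of
the structure factor
\[
S(k)=\frac1N\sum_{x,y\in\Lambda}e^{ik\cdot(x-y)}
\big(\langle n_xn_y\rangle-\rho^2\big)\geq 0.
\]
This property of the density fluctuations also forces condensation.

\begin{theorem}\label{thm:S}
Let $d\geq3$, $U>0$, $\bar\rho>0$ and $1<\alpha<4/3$. There is a constant
$C=C(d,U,\bar\rho,\alpha)$ such that
\begin{equation}\label{eq:S}
\frac\ell L\sum_{q\in2\pi\bZ/L:\ |q|\leq1/\ell}\rho\,S\big(q(e_1-e_2)\big)
\leq C\big(\rho_0+\ell^{-\alpha}\big)
\end{equation}
for all even $L$, all $1\leq N\leq\bar\rho L^d$ and all integers
$1\leq\ell\leq L/8$. In particular, suppose that along a thermodynamic sequence
with positive limiting density we have $S(k)\geq s_0|k|$ for $|k|\leq k_0$,
with $s_0,k_0>0$ fixed. Then $\liminf\rho_0>0$.
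\end{theorem}

Previous proofs of condensation for short-range repulsive interactions fall
mainly into two groups. The first concerns dilute gases. For scattering length
of order $N^{-1+\kappa}$ in the unit box, Adhikari, Brennecke and Schlein
\cite{ABS} proved condensation for $\kappa<1/43$, as a step from the
Gross--Pitaevskii regime $\kappa=0$ towards the thermodynamic limit
$\kappa=2/3$. Fournais \cite{F} and Junge \cite{J} reached values slightly
above $2/5$. In the Gross--Pitaevskii regime, condensation and superfluidity
are both complete \cite{LSY}. Recent preprints of OpenAI \cite{O1,O2} prove
condensation in the thermodynamic limit when the gas parameter is sufficiently
small. The second group relies on reflection positivity \cite{DLS,KLS,ALSSY}. It
reaches strong coupling, but it requires particle-hole symmetry and applies to
hard-core lattice bosons at half filling. The Hamiltonian \eqref{eq:H} has no
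such symmetry. To our knowledge, Theorem~\ref{thm:main} is the first result that
derives condensation from superfluidity in the thermodynamic limit of an
interacting Bose gas, with no restriction on the coupling or the density.

\smallskip

The two theorems are criteria. They do not determine for which $U$ and $\rho$
the ground state is superfluid. In particular, we do not prove the prediction
of \cite{FWGF} that there is a condensate at every non-integer density; we
reduce it to the positivity of $\rs$. Some hypothesis is needed, because there
is no condensate in the Mott phase. We make no claim for $d=2$, for positive
temperature or for the continuum, and we do not expect the exponent in
\eqref{eq:main} to be optimal.

\smallskip

The proof compares two bounds on
\[
\Gamma_s=\gamma(se_1+se_2),\qquad 0\leq s\leq L/2 .
\]
In Section~\ref{sec:dup} we take two copies of the system and find a basis,
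mixing the copies, in which the Hamiltonian has non-positive off-diagonal
entries. In Section~\ref{sec:IR} we apply the diamagnetic inequality in this
basis. The result is an infrared bound, which gives
$\Gamma_s\leq C(\rho_0+s^{-\alpha})$ for every $\alpha<4/3$. Without a
condensate, $\Gamma_s$ is therefore summable.

The second bound, stated in Section~\ref{sec:cur}, says that $\Gamma_s$
dominates the correlation between the currents through two parallel diagonal
planes which are $s$ layers apart. In a superfluid this correlation is of order
$1/s$ at suitable frequencies, so $\Gamma_s$ cannot be summable. We combine the
two bounds in Section~\ref{sec:proof}. The second bound is proved in
Section~\ref{sec:loops}, by splitting the world lines into excursions from a
mirror plane that can be reflected independently. A locality estimate is proved
in Appendix~\ref{sec:LR}.

\smallskip

Several ingredients have predecessors. Duplicated variables are a classical
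source of correlation inequalities \cite{G,Le}, and were used for the
Bose--Hubbard model by Miyao \cite{Mi}. A sign structure like that of
Section~\ref{sec:dup} appears for spin-one bosons in \cite{KT}. The use of a
double commutator to obtain equal-time bounds follows \cite{DLS,KLS}.
Lemma~\ref{lm:mono} is an inequality of Messager--Miracle-Sol\'e type
\cite{MMS}. The loops of Section~\ref{sec:loops} are built in the manner of
Aizenman and Nachtergaele \cite{AN}. Switching in configurations folded along a
mirror is known for Ising random currents \cite{ADTW}, and has recently been
developed for the dimer and quantum XY models in \cite{GCI}, which is the
closest work in method that we know of. Appendix~\ref{sec:LR} follows the
established route to Lieb--Robinson bounds for bosons \cite{KVS,LeR}.

\smallskip

From now on we assume $\rho\leq\bar\rho$. Constants $c,C>0$ may depend on $d$,
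$U$, $\bar\rho$ and on fixed exponents, but never on $L$ or $N$.

\section{The Duplicated Hamiltonian}\label{sec:dup}

Given two independent bosonic modes $a,a'$, we define the modes
\begin{equation}\label{eq:b}
b_+=\frac{a+a'}{\sqrt2},\qquad b_-=\frac{i(a-a')}{\sqrt2}.
\end{equation}
Let $m=a^*a+a'^*a'=b_+^*b_++b_-^*b_-$. Since $b_+^2+b_-^2=2aa'$, we have
\begin{equation}\label{eq:quartic}
a^{*2}a^2+a'^{*2}a'^2=m(m-1)-\tfrac12\big(b_+^{*2}+b_-^{*2}\big)\big(b_+^2+b_-^2\big).
\end{equation}
For two such pairs of modes, labelled by $x$ and $y$,
\begin{equation}\label{eq:quadratic}
\begin{split}
a_x^*a_y+a_x'^*a'_y&=b_{+,x}^*b_{+,y}+b_{-,x}^*b_{-,y},\\
a_x^*a'_y+a_x'^*a_y&=b_{+,x}^*b_{+,y}-b_{-,x}^*b_{-,y}.
\end{split}
\end{equation}
We call the occupation number basis of the modes $b_{\pm,x}$ the
\emph{$b$-basis}.

Let $\cH=H\otimes1+1\otimes H$ describe two copies of the system, with modes
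$a_x$ and $a'_x$, restricted to total particle number $2N$. By
\eqref{eq:quartic} and \eqref{eq:quadratic}, all off-diagonal entries of $\cH$
in the $b$-basis are non-positive.

\begin{lemma}\label{lm:PF}
The lowest eigenvalue of $\cH$ is $2E_N$. Up to a global phase,
$\psi\otimes\psi$ has non-negative coefficients in the $b$-basis. Moreover,
with $E_0=0$,
\begin{equation}\label{eq:convex}
E_{N+1}-E_N\geq E_N-E_{N-1}\geq-2d .
\end{equation}
\end{lemma}

\begin{proof}
The lowest eigenvalue is the minimum of $E_{N_1}+E_{N_2}$ over $N_1+N_2=2N$.
It is attained in the subspace of vectors that are symmetric under exchange of
the copies. This subspace is spanned by the $b$-basis vectors with an even
number of $b_-$-particles. On it $\cH$ is irreducible, since both species can
hop and \eqref{eq:quartic} converts pairs of one species into pairs of the
other. The ground state $\Phi$ in this subspace is therefore unique and
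strictly positive.

The vector obtained by applying
$(b_{+,0}^{*2}+b_{-,0}^{*2})^N=(2a_0^*a_0'^*)^N$ to the vacuum is non-negative
in the $b$-basis, so it is not orthogonal to $\Phi$. It has $N$ particles in
each copy. Hence the projection of $\Phi$ onto the sector $N_1=N_2=N$ is a
non-zero ground state of $\cH$. It follows that the lowest eigenvalue is
$2E_N$, and by uniqueness $\Phi$ is a multiple of $\psi\otimes\psi$.

In particular $E_{N+1}+E_{N-1}\geq2E_N$. The argument holds for every
$N\geq1$, and $E_1=-2d$. This gives \eqref{eq:convex}.
\end{proof}

\begin{lemma}\label{lm:mom}
For every $p\in\bN$ there is a constant $C$ with $\langle n_x^p\rangle\leq C$.
\end{lemma}

\begin{proof}
Fix $x$, drop it from the notation, and let $p\geq2$. The operator
\[
m^{p-2}b_-^{*2}b_+^2=-\tfrac14m^{p-2}(a^*-a'^*)^2(a+a')^2
\]
has non-negative entries in the $b$-basis. By Lemma~\ref{lm:PF}, its
expectation in $\psi\otimes\psi$ is non-negative. Only the terms that conserve
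the particle number of each copy contribute. Let $n,n'$ be independent random
variables with the law of $n_x$, and $m=n+n'$. We obtain
\[
\bE\big[m^{p-2}\big(n(n-1)+n'(n'-1)-4nn'\big)\big]\leq0,
\]
that is, $\bE\, m^p\leq\bE\, m^{p-1}+6\,\bE[m^{p-2}nn']$. By independence, the
right side involves only moments of $n$ of order at most $p-1$. The claim
follows by induction from $\bE\, n=\rho$.
\end{proof}

The same change of variables can be applied to the two halves of a single
system.

\begin{lemma}\label{lm:mono}
The function $\gamma$ is even in each coordinate, and
$\gamma(z+e_i)\leq\gamma(z)$ whenever $0\leq z_i<L/2$.
\end{lemma}

\begin{proof}
Evenness follows from the symmetries of $\psi$, and we may take $i=1$. Let
$Rx=(1-x_1,x_2,\dots,x_d)$. For $1\leq x_1\leq L/2$, define $b_{\pm,x}$ by
\eqref{eq:b} with $a=a_x$ and $a'=a_{Rx}$. The bonds joining the two halves of
$\Lambda$ have the form $\{x,Rx\}$. By the second line of
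\eqref{eq:quadratic}, they give diagonal terms in the $b$-basis. All other
terms of $H$ have non-positive off-diagonal entries, as before. So $H$ has a
ground state which is non-negative in the $b$-basis, and by uniqueness it is a
multiple of $\psi$. For $x=z+e_1$ and $y=e_1$ we conclude that
\[
0\leq\langle b_{-,x}^*b_{-,y}\rangle=\gamma(x-y)-\gamma(x-Ry)
=\gamma(z)-\gamma(z+e_1).\qedhere
\]
\end{proof}

\section{Infrared Bound}\label{sec:IR}

For $k\in\Lambda^*$, let $\hat a_k=V^{-1/2}\sum_xe^{-ik\cdot x}a_x$ and
$\nu_k=\langle\hat a_k^*\hat a_k\rangle$. Since $\nu$ is the Fourier transform
of $\gamma\geq0$, we have $0\leq\nu_k\leq\nu_0=\rho_0V$.

\begin{prop}\label{prop:IR}
For $i=1,\dots,d$,
\begin{equation}\label{eq:IR}
\frac1V\sum_{k\in\Lambda^*}\sin^2(k_i)\,\nu_k^2(\nu_k+1)\leq\rho\,(2d+U\rho).
\end{equation}
\end{prop}

\begin{proof}
Let $n_{\pm,k}$ be the number of $b_\pm$-particles with momentum $k$. The
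hopping in direction $i$ contributes $-\sum_k2\cos(k_i)(n_{+,k}+n_{-,k})$ to
$\cH$. Define $\cH_\theta$ by replacing this term with
\[
-\sum_k\big[2\cos(k_i+\theta)\,n_{+,k}+2\cos(k_i-\theta)\,n_{-,k}\big].
\]
In the $b$-basis this only multiplies off-diagonal entries by phases. Hence
$\langle\Phi,\cH_\theta\Phi\rangle\geq\langle|\Phi|,\cH|\Phi|\rangle$ for every
$\Phi$, the modulus being taken in that basis. Lemma~\ref{lm:PF} gives
$\cH_\theta\geq2E_N$.

By \eqref{eq:quadratic}, $\cH_\theta=\cH+(1-\cos\theta)\mathcal T+\sin\theta\,
\mathcal W$, where $\mathcal T\leq4N$ and
\[
\mathcal W=\sum_k2\sin(k_i)\big(\hat a_k^*\hat a'_k+\hat a_k'^*\hat a_k\big).
\]
We evaluate $\cH_\theta-2E_N$ in $\Psi+\theta\xi$, where
\[
\Psi=\psi\otimes\psi,\qquad
\xi=-\sum_k\lambda_k\,\hat a_k^*\psi\otimes\hat a_k\psi
\]
and the $\lambda_k$ are real. The terms of order zero and one in $\theta$
vanish. The term of order $\theta^2$ gives
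\begin{equation}\label{eq:second}
2N+2\operatorname{Re}\langle\xi,\mathcal W\Psi\rangle
+\langle\xi,(\cH-2E_N)\xi\rangle\geq0 .
\end{equation}

Let $\mu=E_{N+1}-E_N$ and $K=H-E_N-\mu(\cN-N)$, with $\cN$ the particle number.
Then $K\psi=0$ and $\cH-2E_N=K\otimes1+1\otimes K$. By \eqref{eq:convex},
$K\geq0$ on the sectors with $N\pm1$ particles. The numbers
$p_k=\langle\hat a_kK\hat a_k^*\rangle$ and
$h_k=\langle\hat a_k^*K\hat a_k\rangle$ are therefore non-negative, and
\[
p_k+h_k=\big\langle[\hat a_k,[K,\hat a_k^*]]\big\rangle
=-2\sum_{j=1}^d\cos k_j-\mu+2U\rho\leq\Omega:=4d+2U\rho .
\]
The momentum of each copy is conserved, so different $k$ do not mix. We find
\[
\begin{split}
\langle\xi,\mathcal W\Psi\rangle&=-\sum_k2\lambda_k\sin(k_i)\,\nu_k(\nu_k+1),\\
\langle\xi,(\cH-2E_N)\xi\rangle&=\sum_k\lambda_k^2\big[p_k\nu_k+(\nu_k+1)h_k\big]
\leq\Omega\sum_k\lambda_k^2(\nu_k+1).
\end{split}
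\]
With $\lambda_k=2\nu_k\sin(k_i)/\Omega$, the bound \eqref{eq:second} yields
$\sum_k\sin^2(k_i)\nu_k^2(\nu_k+1)\leq N\Omega/2$.
\end{proof}

The following consequence is the only place where we need $d\geq3$.

\begin{cor}\label{cor:decay}
Let $1<\alpha<4/3$. There is a constant $C$ such that
\begin{equation}\label{eq:decay}
\Gamma_s\leq2^d\rho_0+Cs^{-\alpha}\qquad\text{for all }1\leq s\leq L/2.
\end{equation}
\end{cor}

\begin{proof}
The Fej\'er kernel $F_s(q)=\big|s^{-1}\sum_{j=0}^{s-1}e^{iqj}\big|^2$ satisfies
\begin{equation}\label{eq:Fejer}
0\leq F_s(q)\leq\min\Big\{1,\frac{\pi^2}{s^2q^2}\Big\},\qquad
\frac1L\sum_qF_s(q)=\frac1s ,
\end{equation}
where $q$ ranges over $(2\pi\bZ/L)\cap(-\pi,\pi]$. By Lemma~\ref{lm:mono},
$\Gamma_s\leq\gamma(y-y')$ for all $y,y'$ in the square
$\{0,\dots,s-1\}^2\times\{0\}^{d-2}$. Averaging over $y$ and $y'$ gives
\[
\Gamma_s\leq\frac1V\sum_kF_s(k_1)F_s(k_2)\,\nu_k .
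\]
Let $w(k)=(\sum_i\sin^2k_i)^{1/2}$. This function is comparable to the
periodic distance from $k$ to the set $\{0,\pi\}^d\subset\Lambda^*$. The $2^d$
points of this set contribute at most $2^d\rho_0$. For the other points we use
H\"older's inequality, \eqref{eq:IR} and $F_s\leq1$:
\[
\Gamma_s\leq2^d\rho_0+C\bigg(\frac1V\sum_{k:\,w(k)>0}
\frac{F_s(k_1)F_s(k_2)}{w(k)}\bigg)^{2/3}.
\]
The momenta with $0<w(k)<1/s$ contribute at most $Cs^{1-d}\leq Cs^{-2}$ to the
bracket. For the remaining ones, $1/w(k)\leq\min\{s,1/|\sin k_3|\}$, and the
average of this minimum over $k_3$ is at most $C\log(2s)$. By
\eqref{eq:Fejer}, the bracket is at most $Cs^{-2}\log(2s)$.
\end{proof}

\section{Current and Density Correlations}\label{sec:cur}

We slice $\Lambda$ into diagonal layers, according to the value of
\[
s(x)=x_1-x_2\in\bZ/L\bZ .
\]
Each layer has $A=L^{d-1}$ sites. A site $x$ in layer $s$ has two neighbours in
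layer $s+1$, namely $x+e_1$ and $x-e_2$. We define the particle number in layer
$s$ and the current from layer $s$ to layer $s+1$ by
\[
N_s=\sum_{s(x)=s}n_x,\qquad j_s=i(u_s-u_s^*),\qquad
u_s=\sum_{s(x)=s}\big(a^*_{x+e_1}+a^*_{x-e_2}\big)a_x .
\]
Let $\bar H=H-E_N$. The vectors $ij_s\psi$ are real and orthogonal to $\psi$.
In particular, $\langle j_r\psi,f(\bar H)j_s\psi\rangle$ is symmetric in $r,s$
for every function $f$, and it depends only on $s-r$. For a frequency
$\omega>0$ we set
\begin{equation}\label{eq:Pi}
\Pi(s)=2\gamma(e_1)\,\delta_{s,0}-\frac1A\Big\langle j_0\psi,
\frac{\bar H}{\bar H^2+\omega^2}\,j_s\psi\Big\rangle,\qquad
P(s)=\Pi(s)+\Pi(s+1).
\end{equation}
The function $\Pi$ is real and even on $\bZ/L\bZ$.

\begin{lemma}\label{lm:Kubo}
We have $0\leq\rs\leq\rho$ and, for every $\omega>0$,
$\;2\rs\leq\sum_{s=0}^{L/2-1}P(s)$.
\end{lemma}

\begin{proof}
The diamagnetic inequality $E_N(\theta)\geq E_N$ gives $\rs\geq0$. Let
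$J_l=i\sum_x(a^*_{x+e_l}a_x-a_x^*a_{x+e_l})$. Second order perturbation theory
for the simple eigenvalue $E_N$ gives
\[
\rs=\gamma(e_1)-V^{-1}\langle J_1\psi,\bar H^{-1}J_1\psi\rangle\leq\rho .
\]
The same formula holds with $J_2$, and the reflection $x_1\mapsto-x_1$ shows
that $\langle J_1\psi,\bar H^{-1}J_2\psi\rangle=0$. Put $J=\sum_sj_s=J_1-J_2$.
Since $1/E\geq E/(E^2+\omega^2)$ for $E>0$,
\[
2\rs=2\gamma(e_1)-V^{-1}\langle J\psi,\bar H^{-1}J\psi\rangle
\leq\sum_{s\in\bZ/L\bZ}\Pi(s)=\sum_{s=0}^{L/2-1}P(s).\qedhere
\]
\end{proof}

The next proposition is the main step of the paper. It bounds correlations of
currents and densities by the one-particle density matrix, with absolute
constants. Its proof is given in Section~\ref{sec:loops}. We write
\[
v(s)=A^{-1}\big(\langle N_0N_s\rangle-\langle N_0\rangle\langle N_s\rangle\big).
\]

\begin{prop}\label{prop:mirror}
\begin{enumerate}
\item[i)] For every $\omega>0$,
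\begin{align}
|P(s)|&\leq4\,\Gamma_s &&\text{for }0\leq s<L/2,\label{eq:P1}\\
|P(s)-P(s-1)|&\leq\omega\,\Gamma_s &&\text{for }1\leq s<L/2.\label{eq:P2}
\end{align}
\item[ii)] There is a real odd function $B$ on $\bZ/L\bZ$ with
$|B(s)|\leq\Gamma_s$ for $0\leq s\leq L/2$ and
\begin{equation}\label{eq:B}
v(s)+v(s+1)=B(s)-B(s+1)\qquad\text{for all }s.
\end{equation}
\end{enumerate}
\end{prop}

If we summed \eqref{eq:P1} over all $s$, the term $\rho_0$ in
\eqref{eq:decay} would be multiplied by $L$. To avoid this we use the following
locality estimate, proved in Appendix~\ref{sec:LR}.

\begin{prop}\label{prop:loc}
For every $\eps>0$ there is a constant $C$ such that
\[
\sum_{R<s\leq L/2}|\Pi(s)|\leq C\omega
\]
for all $0<\omega\leq1$ and all integers $R\geq\omega^{-(d+1+\eps)}$.
\end{prop}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:S}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
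We may assume $\rs>0$. Choose $\alpha<4/3$ close to $4/3$ and $\eps>0$ small,
so that $\eta=\alpha(d+1+\eps)$ satisfies
\begin{equation}\label{eq:eta}
1+\frac\eta{\alpha-1}\leq4d+6 .
\end{equation}
This is possible because the left side tends to $4d+5$.

Let $1\leq\ell<L/2$ be an integer, and put $\omega=\ell^{-\alpha}$ and
$R=\lceil\ell^\eta\rceil$. We split the sum in Lemma~\ref{lm:Kubo} into three
parts. For $0\leq s\leq\ell$, Proposition~\ref{prop:mirror} and
Corollary~\ref{cor:decay} give
\[
|P(s)|\leq|P(\ell)|+\omega\sum_{r=1}^\ell\Gamma_r
\leq C(\rho_0+\ell^{-\alpha})+C\omega(\rho_0\ell+1)
\leq C(\rho_0+\ell^{-\alpha}),
\]
where we used $\alpha>1$. For $\ell<s\leq R$ they give
$|P(s)|\leq C(\rho_0+s^{-\alpha})$. By Proposition~\ref{prop:loc}, the terms
with $s>R$ add up to at most $C\ell^{-\alpha}$. Altogether,
\begin{equation}\label{eq:final}
\rs\leq C_1\big(\rho_0\,\ell^\eta+\ell^{1-\alpha}\big)
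\qquad\text{for all }1\leq\ell<L/2 .
\end{equation}

Now let $\ell=\lceil(2C_1/\rs)^{1/(\alpha-1)}\rceil$. Since $\rs\leq\bar\rho$,
we have $\ell\leq C\rs^{-1/(\alpha-1)}$. If $\ell<L/2$, then \eqref{eq:final}
gives $\rho_0\geq c\,\rs\,\ell^{-\eta}$. If $\ell\geq L/2$, the same bound
follows from
\[
\rho_0\geq\gamma(0)/V=\rho L^{-d}\geq\rs\,(2\ell)^{-d}
\]
and $\eta>d$. In both cases $\rho_0\geq c\,\rs^{\,1+\eta/(\alpha-1)}$. With
\eqref{eq:eta} and $\rs\leq\bar\rho$, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
Let $\hat v(q)=\sum_sv(s)e^{iqs}$. Then
$\hat v(q)=\rho S(q(e_1-e_2))\geq0$. We take the Fourier transform of
\eqref{eq:B} and multiply by $(1+e^{iq})/2$. Since $B$ is odd,
\[
(1+\cos q)\,\hat v(q)=-\sin q\sum_{|s|<L/2}B(s)\sin(qs).
\]
Multiplying by $F_\ell(q)^2$ and averaging over $q$, we obtain
\[
\frac1L\sum_q(1+\cos q)F_\ell(q)^2\,\hat v(q)
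\leq2\sum_{1\leq s<L/2}\Gamma_s\,|\kappa(s)|,\qquad
\kappa(s)=\frac1L\sum_qF_\ell(q)^2\sin q\,\sin(qs).
\]
The trigonometric polynomial $F_\ell(q)^2\sin q$ has degree $2\ell-1$, so
$\kappa(s)=0$ for $2\ell\leq s<L/2$. By \eqref{eq:Fejer},
\[
|\kappa(s)|\leq\frac sL\sum_qq^2F_\ell(q)^2\leq\pi^2s\,\ell^{-3}.
\]
Corollary~\ref{cor:decay} therefore bounds the right side by
$C\ell^{-1}(\rho_0+\ell^{-\alpha})$. On the left side all terms are
non-negative, and $(1+\cos q)F_\ell(q)^2\geq c$ for $|q|\leq1/\ell$. This
proves \eqref{eq:S}.

If $S(k)\geq s_0|k|$ for small $k$, then for every large fixed $\ell$ the lower
limit of the left side of \eqref{eq:S} is at least $c'/\ell$, with $c'>0$
independent of $\ell$. Since $\alpha>1$, we can fix $\ell$ with
$c'/\ell>C\ell^{-\alpha}$. Then $\liminf\rho_0>0$.
\end{proof}

\section{Analysis of Reflected World Lines}\label{sec:loops}

In this section we prove Proposition~\ref{prop:mirror}. We work at inverse
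temperature $\beta$ and let $\beta\to\infty$ at the end, with $L$ and $N$
fixed. Let $\langle\,\cdot\,\rangle_\beta$ be the $N$-particle Gibbs state,
$Z=\tr e^{-\beta H}$ and $\gamma_\beta(x)=\langle a_x^*a_0\rangle_\beta$. We
use the reflection and the mirror
\[
\sigma x=(x_2,x_1,x_3,\dots,x_d)=x-s(x)(e_1-e_2),\qquad
\cM=\{x:s(x)=0\}.
\]
The map $\sigma$ is an automorphism of the graph $\Lambda$. It sends layer $s$
to layer $-s$, and its set of fixed points is $\cM$. The set $\cM$ does not
disconnect the torus, and the argument does not require that it does.

\subsection{World Lines with Links}

On $\ell^2(\Lambda^N)$, let $\mathcal A_i$ be the adjacency matrix acting on
the $i$-th coordinate. Let $\Theta_{ij}$ exchange the coordinates $i$ and $j$,
and let $\chi_{ij}=\mathbf 1(x_j=\sigma x_i\neq x_i)$. We define
\begin{equation}\label{eq:Hhat}
\widehat H=-\sum_i\mathcal A_i-\frac U2\sum_{i<j}\chi_{ij}(1+\Theta_{ij})+Q,
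\qquad Q=U\sum_{i<j}\mathbf 1\big(x_j\in\{x_i,\sigma x_i\}\big).
\end{equation}
This operator commutes with permutations. On symmetric functions its last two
terms add up to $U\sum_{i<j}\mathbf 1(x_i=x_j)$, so it agrees with $H$ there.
Hence $Z=(N!)^{-1}\sum_\pi\tr(\pi e^{-\beta\widehat H})$, the sum being over
all permutations.

We expand the exponential in the first two terms of \eqref{eq:Hhat}. The Dyson
series converges absolutely, since the space is finite dimensional. It writes
$Z$ as the total mass of a positive measure on \emph{configurations}. A
configuration consists of a permutation $\pi$, finitely many events at distinct
times in $(0,\beta)$, and $N$ paths $x_i:[0,\beta]\to\Lambda$ which are
constant between events and satisfy $x_i(\beta)=x_{\pi(i)}(0)$. There are two
kinds of events.
\begin{itemize}
\item At a \emph{hop}, one particle moves to a neighbouring site.
\item A \emph{link} involves two particles at sites $x\notin\cM$ and
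$\sigma x$. They either both stay, or they exchange their positions.
\end{itemize}
With respect to Lebesgue measure on the ordered event times and counting
measure on the other data, a configuration has weight
\begin{equation}\label{eq:weight}
\frac1{N!}\Big(\frac U2\Big)^{\#\text{links}}
\exp\Big(-\int_0^\beta Q\big(x_1(\tau),\dots,x_N(\tau)\big)\,d\tau\Big).
\end{equation}
We write $\bE$ for the expectation in the normalized measure.

The operator $\sum_i|y\rangle\langle x|_i$ commutes with permutations and
restricts to $a_y^*a_x$. Inserting it in the trace at time $\tau$ gives the same
expansion with one extra, distinguished event, at which a particle jumps from
$x$ to $y$. The total mass of these \emph{configurations with a jump} is
$Z\gamma_\beta(y-x)$. When $x$ and $y$ are neighbours, a configuration with a
jump is an ordinary configuration with a marked hop. The same holds for several
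insertions. Thus correlations of hops and occupation numbers under $\bE$ are the
usual time-ordered correlations of $\langle\,\cdot\,\rangle_\beta$. In
particular, they are translation invariant.

\subsection{Excursions}

At every link we cut the two paths involved. We join the two ends just before
the link to each other, and likewise the two ends just after it. We also join
the end of path $i$ at time $\beta$ to the start of path $\pi(i)$. This
arranges the world lines into finitely many closed loops.

Consider a loop that visits $\cM$, and remove the stretches that it spends in
$\cM$. Each remaining arc, together with the two hops at its ends, is called an
\emph{excursion}. Loops that avoid $\cM$ contain no excursions. Every hop
between $\cM$ and its complement is an end of exactly one excursion.

To \emph{flip} an excursion means to apply $\sigma$ to all of its positions.
The result is again a configuration, for the following reasons.
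\begin{itemize}
\item Hops inside the excursion remain hops, because $\sigma$ is a graph
automorphism.
\item The two end hops remain hops, because $\sigma$ also fixes each site of
$\cM$.
\item Two ends joined at a link are reflected together, so they still occupy
$x$ and $\sigma x$. Only the alternative between staying and exchanging can
change.
\item Ends joined across time $\beta$ are reflected together.
\end{itemize}
A flip does not change $\pi$, the event times, the particles involved in each
event, or the sets $\{x_i(\tau),\sigma x_i(\tau)\}$. It therefore preserves the
weight \eqref{eq:weight} and the decomposition into excursions. Flips of
different excursions commute. So, given a configuration up to flips, the two
possible positions of each excursion are chosen by independent fair coins.

The next lemma relates excursions to the one-particle density matrix.

\begin{lemma}\label{lm:exc}
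\begin{enumerate}
\item[i)] Let $x\notin\cM$ and $\tau\in[0,\beta)$. The expected number of
particles which are at $x$ at time $\tau$ and lie on an excursion is at most
$\gamma_\beta(\sigma x-x)$.
\item[ii)] Let $x,y$ be neighbours. The expected number of hops from $x$ to $y$
which belong to excursions is at most $\beta\,\gamma_\beta(\sigma y-x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with ii). Consider a configuration with a marked hop from $x$ to $y$
at time $\tau$, which belongs to an excursion. Starting just after this hop,
follow the loop until it is in $\cM$ for the first time. This traces out a part
of the excursion, which is empty if $y\in\cM$. It does not return to the marked
hop, because an excursion is an arc.

Apply $\sigma$ to this part only. By the four observations above, all
constraints remain satisfied, except that the marked particle now jumps from
$x$ to $\sigma y$. We obtain a configuration with a jump, with the same event
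times and the same weight. The map is injective, since it is undone by
following the loop from the jump to $\cM$ and reflecting again. The mass of the
marked configurations is thus at most
$\int_0^\beta Z\gamma_\beta(\sigma y-x)\,d\tau$, which proves ii).

For i) we mark a particle at $x$ at time $\tau$ and apply the same map with
$y=x$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mirror}}

Let $\ph:[0,\beta]\to\mathbb C$ be smooth. Let $X_s$ be the sum of $\ph(\tau)$
over the times of all hops from layer $s$ to layer $s+1$, minus the same sum
over the hops from layer $s+1$ to layer $s$. Links do not change occupation
numbers. The number $N_s(\tau)$ of particles in layer $s$ therefore obeys the
continuity equation
\begin{equation}\label{eq:cont}
X_{s-1}-X_s=\int_0^\beta\ph\,dN_s
=\big(\ph(\beta)-\ph(0)\big)N_s(0)-\int_0^\beta\ph'(\tau)N_s(\tau)\,d\tau .
\end{equation}
For $0\leq s<L/2$ we introduce the combinations
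\[
Y_s=X_s+X_{-s-1},\qquad D_s(\tau)=N_s(\tau)-N_{-s}(\tau),
\]
which are odd under $\sigma$. Each is a sum of contributions $Y_s(\mathcal E)$
or $D_s(\tau;\mathcal E)$ from the excursions $\mathcal E$, plus a contribution
from the loops that avoid $\cM$. Flipping $\mathcal E$ reverses the sign of its
own contribution and leaves all others unchanged.

The hops counted by $Y_0$ are exactly the end hops of the excursions. Hence
\[
Y_0=\sum_{\mathcal E}Y_0(\mathcal E),\qquad
|Y_0(\mathcal E)|\leq2\|\ph\|_\infty .
\]
Averaging over the independent flips, we get
\[
\bE\big[Y_0\overline{Y_s}\big]
=\bE\sum_{\mathcal E}Y_0(\mathcal E)\overline{Y_s(\mathcal E)},\qquad
\bE\big[Y_0D_s(\tau)\big]=\bE\sum_{\mathcal E}Y_0(\mathcal E)D_s(\tau;\mathcal E).
\]
The variable $Y_s$ counts hops along $8A$ oriented bonds $(x,y)$. For each of
them, $\sigma y-x$ equals $se_1+(s+1)e_2$ up to signs and a permutation of the
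coordinates. For $s\geq1$, the variable $D_s$ involves $2A$ sites $x$, and for
each of them $\sigma x-x=\pm s(e_1-e_2)$. Lemma~\ref{lm:exc} thus gives
\begin{align}
\big|\bE\big[Y_0\overline{Y_s}\big]\big|
&\leq16A\beta\,\|\ph\|_\infty^2\,\gamma_\beta\big(se_1+(s+1)e_2\big),\label{eq:YY}\\
\big|\bE\big[Y_0D_s(\tau)\big]\big|
&\leq4A\,\|\ph\|_\infty\,\gamma_\beta(se_1+se_2).\label{eq:YD}
\end{align}

To prove part i), take $\ph(\tau)=e^{i\omega\tau}$ and
$\beta\in(2\pi/\omega)\bN$. In $X_r\overline{X_s}$ we separate the terms in
which the two hops coincide from those in which they differ. With
$j_r[\tau]=e^{\tau H}j_re^{-\tau H}$, and using the periodicity of $\ph$, this
gives
\[
\frac1\beta\,\bE\big[X_r\overline{X_s}\big]
=\delta_{r,s}\langle u_s+u_s^*\rangle_\beta
-\int_0^\beta e^{i\omega\tau}\big\langle j_r[\tau]\,j_s\big\rangle_\beta\,d\tau .
\]
As $\beta\to\infty$, the first term tends to $4A\gamma(e_1)\delta_{r,s}$. The
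ground state is unique and $\langle j_s\rangle=0$. The integrals over
$[0,\beta/2]$ and $[\beta/2,\beta]$ therefore tend to
\[
\langle j_r\psi,(\bar H-i\omega)^{-1}j_s\psi\rangle\qquad\text{and}\qquad
\langle j_s\psi,(\bar H+i\omega)^{-1}j_r\psi\rangle .
\]
Comparing with \eqref{eq:Pi}, we see that
$(2A\beta)^{-1}\bE[X_r\overline{X_s}]\to\Pi(s-r)$. Since $\Pi$ is even,
\[
\frac1{4A\beta}\,\bE\big[Y_0\overline{Y_s}\big]\longrightarrow P(s).
\]
Now \eqref{eq:P1} follows from \eqref{eq:YY} and Lemma~\ref{lm:mono}. By
\eqref{eq:cont}, we have $Y_s-Y_{s-1}=\int_0^\beta\ph'(\tau)D_s(\tau)\,d\tau$.
Since $|\ph'|=\omega$, \eqref{eq:P2} follows from \eqref{eq:YD}.

To prove part ii), take $\ph(\tau)=1/2-\tau/\beta$ and set
$B_\beta(s)=A^{-1}\bE[Y_0N_s(0)]$. Applying $\sigma$ to the whole configuration
shows that $B_\beta$ is odd, so it vanishes at $0$ and $L/2$. For
$1\leq s<L/2$, \eqref{eq:YD} gives
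\[
|B_\beta(s)|=\frac1{2A}\big|\bE[Y_0D_s(0)]\big|\leq\gamma_\beta(se_1+se_2).
\]
By translation invariance and \eqref{eq:cont},
\[
\begin{split}
B_\beta(s)-B_\beta(s+1)&=\frac1A\,\bE\big[(X_0-X_{-2})N_s(0)\big]\\
&=\frac1A\sum_{r=-1}^0\bE\Big[\Big(N_r(0)-\frac1\beta\int_0^\beta N_r(\tau)\,
d\tau\Big)N_s(0)\Big].
\end{split}
\]
The ground state is unique, so the time average of $\bE[N_r(\tau)N_s(0)]$ tends
to $\langle N_r\rangle\langle N_s\rangle$ as $\beta\to\infty$. The right side
thus converges to $v(s)+v(s+1)$. Any limit point $B$ of $B_\beta$ has the
required properties. \qed

\appendix

\section{Analysis of Distant Currents}\label{sec:LR}

Here we prove Proposition~\ref{prop:loc}. As in \cite{KVS,LeR}, we bound the
transport of particles, truncate the occupation numbers, and apply the
Lieb--Robinson argument to the truncated dynamics.

For a bond $e=\{x,y\}$, with either orientation, let
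\[
n_e=n_x+n_y,\qquad h_e=-(a_y^*a_x+a_x^*a_y),\qquad j_e=i(a_y^*a_x-a_x^*a_y).
\]
Both $h_e$ and $j_e$ commute with $n_e$, and $h_e^2,\,j_e^2\leq n_e^2$. We
write $O(t)=e^{itH}Oe^{-itH}$, and distances are graph distances.

\begin{lemma}\label{lm:LR}
Let $p\geq d+2$ be an integer. There is a constant $C$ such that
\begin{equation}\label{eq:LR}
\big|\big\langle[j_e(t),j_{e'}]\big\rangle\big|\leq C(1+t)^{(d+1)p}\,r^{d+2-p}
\end{equation}
for all $t\geq0$ and all bonds $e,e'$ at distance $r\geq1$.
\end{lemma}

\begin{proof}
Let $T=1+t$ and $M=\lfloor\delta r/T\rfloor$, where $\delta\in(0,1/2)$ is a
small constant depending on $d$. By Lemma~\ref{lm:mom}, the left side of
\eqref{eq:LR} is at most $2\|j_e\psi\|\|j_{e'}\psi\|\leq C$. This proves the
claim if $r<T/\delta$. We may therefore assume $M\geq1$, so that
$M\geq\delta r/(2T)$ and $r\geq2$.

Let $\Lambda'$ be the set of sites at distance at most $r+1$ from $e$. For
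bonds $f\subset\Lambda'$ put
\[
\wt h_f=\mathbf 1(n_f\leq M)\,h_f,\qquad \wt j_f=\mathbf 1(n_f\leq M)\,j_f .
\]
These operators are self-adjoint with norm at most $M$, and for every vector
$\xi$
\begin{equation}\label{eq:trunc}
\|(h_f-\wt h_f)\xi\|,\ \|(j_f-\wt j_f)\xi\|\leq M^{1-p}\|n_f^p\,\xi\| .
\end{equation}
Let $\wt H$ be obtained from $H$ by replacing $h_f$ with $\wt h_f$ for all
$f\subset\Lambda'$.

\smallskip

\emph{Step 1: transport.} We claim that, for $\xi=\psi$ and for
$\xi=\wt j_{e'}\psi$,
\begin{equation}\label{eq:transport}
\|n_z^p\,e^{-it'H}\xi\|\leq CT^{dp}\qquad
\text{for all }z\in\Lambda,\ 0\leq t'\leq T.
\end{equation}
Let $g(x)=\exp(-\operatorname{dist}(x,z)/T)$ and $G=1+\sum_xg(x)n_x$. A hop
along $f=\{x,y\}$ changes $G$ by at most $Cg(x)/T$. Since $G\geq1$, it changes
$G^{2p}$ by at most $CT^{-1}g(x)G^{2p-1}$. Each row of $h_f$ has at most two
non-zero entries, of modulus at most $n_f$. The Schur test gives
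\[
\pm i[h_f,G^{2p}]\leq CT^{-1}g(x)\,n_f\,G^{2p-1}.
\]
Summing over $f$, we get $\pm i[H,G^{2p}]\leq CT^{-1}G^{2p}$. By Gronwall's
lemma, $\|G^pe^{-it'H}\xi\|\leq C\|G^p\xi\|$. Lemma~\ref{lm:mom} gives
$\|\xi\|+\|n_x^p\xi\|\leq C$ for all $x$. Minkowski's inequality then yields
$\|G^p\xi\|\leq C(1+\sum_xg(x))^p\leq CT^{dp}$. Since $n_z\leq G$, this proves
\eqref{eq:transport}.

\smallskip

\emph{Step 2: truncation.} The set $\Lambda'$ contains at most $Cr^d$ bonds.
For the same two vectors $\xi$, Duhamel's formula, \eqref{eq:trunc} and
\eqref{eq:transport} give
\[
\big\|(e^{-itH}-e^{-it\wt H})\xi\big\|
\leq\int_0^t\big\|(H-\wt H)e^{-it'H}\xi\big\|\,dt'
\leq Cr^dM^{1-p}T^{dp+1}.
\]
In $\langle j_e(t)j_{e'}\rangle=\langle j_e\psi,e^{-it\bar H}j_{e'}\psi\rangle$
we first replace both currents by their truncations. By \eqref{eq:trunc} and
Lemma~\ref{lm:mom}, this costs at most $CM^{1-p}$. The result is
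$\langle e^{-itH}\psi,\wt j_e\,e^{-itH}\wt j_{e'}\psi\rangle$, and in it we
replace $H$ by $\wt H$ twice. Taking imaginary parts, we conclude that
\begin{equation}\label{eq:step2}
\big|\big\langle[j_e(t),j_{e'}]\big\rangle\big|
\leq\big\|[e^{it\wt H}\wt j_e\,e^{-it\wt H},\wt j_{e'}]\big\|
+Cr^dM^{2-p}T^{dp+1}.
\end{equation}
Since $M\geq\delta r/(2T)$, the last term is bounded by the right side of
\eqref{eq:LR}.

\smallskip

\emph{Step 3: the truncated dynamics.} For a bond $f$, let $C_f(t)$ be the
supremum of $\|[e^{it\wt H}Oe^{-it\wt H},\wt j_{e'}]\|$ over all
number-conserving operators $O$ of norm one acting on the two sites of $f$.
Then $C_f(t)\leq2M$, and $C_f(0)=0$ if $f\cap e'=\emptyset$. The terms of
$\wt H$ supported in $f$ map this set of operators onto itself under
conjugation. Passing to the interaction picture with respect to them gives the
usual Lieb--Robinson inequality \cite{LR,NRSS},
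\[
C_f(t)\leq C_f(0)+2M\sum_{f'\neq f:\ f'\cap f\neq\emptyset}\ \int_0^tC_{f'}(t')\,dt',
\]
valid as long as all bonds $f'$ in the sum lie in $\Lambda'$. The sum has fewer
than $4d$ terms. We iterate $r-1$ times, starting from $f=e$. All bonds reached
in this way lie in $\Lambda'$ and are disjoint from $e'$. Since $Mt\leq\delta r$,
we get for $\delta$ small enough
\[
C_e(t)\leq2M\,\frac{(8dMt)^{r-1}}{(r-1)!}\leq2M\,2^{-(r-1)} .
\]
The first term on the right side of \eqref{eq:step2} is therefore at most
$4r^22^{-r}\leq Cr^{d+2-p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
We have $E/(E^2+\omega^2)=\int_0^\infty e^{-\omega t}\sin(Et)\,dt$. For the
layer currents,
$\langle[j_0(t),j_s]\rangle=-2i\langle j_0\psi,\sin(t\bar H)j_s\psi\rangle$.
Hence, for $s\neq0$,
\[
|\Pi(s)|\leq\frac1{2A}\int_0^\infty e^{-\omega t}\,
\big|\big\langle[j_0(t),j_s]\big\rangle\big|\,dt .
\]
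The operator $j_0$ is a sum of $2A$ bond currents. For $R<s\leq L/2$, the bonds
of $j_s$ are at distance at least $R$ from those of $j_0$. At most $Cr^{d-1}$
bonds are at distance $r$ from a given bond. Lemma~\ref{lm:LR}, with
$p\geq2d+3$, gives
\[
\sum_{R<s\leq L/2}|\Pi(s)|\leq C\omega^{-(d+1)p-1}\sum_{r\geq R}r^{2d+1-p}
\leq C\omega^{\,\eps p-1-(2d+2)(d+1+\eps)} .
\]
We choose $p$ so large that the last exponent is at least one.
\end{proof}

\end{document}
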